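\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\DeclareMathOperator{\med}{med}

\title{Finitely many vertex links triangulate all PL $n$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The valence of a triangulated $n$--manifold is the largest number of $n$--simplices that share a vertex. A smooth $n$--manifold is nearly flat at small scales, so it has a triangulation whose valence is bounded in terms of $n$ alone. A piecewise linear manifold does not become simpler at small scales, and from dimension $8$ on it need not be smoothable. We show that such a bound holds nevertheless: in each dimension, one finite list of vertex links suffices to triangulate every compact PL manifold. The proof places $M\times D^k$ in a manifold that depends only on $n$, and then removes the extra dimensions one at a time by applying the Cairns--Hirsch theorem on the faces of a cube. It follows that every closed connected PL $n$--manifold is the quotient of one Coxeter complex by a finite index subgroup of one Coxeter group.
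\end{abstract}

\maketitle

Let $N$ be a positive integer. The following objects are used throughout.
\begin{itemize}
\item $Q=[0,1]^N$. If $F$ is a face of $Q$, then $F^\circ$ is its relative interior, and the \emph{free coordinates} of $F$ are those that are not constant on it. A homeomorphism of $Q$ is \emph{face-preserving} if it carries each $F^\circ$ onto itself.
\item For $1\le i\le N$ and $e\in\{0,1\}$, the projection $\pi_{i,e}\colon Q\to Q$ replaces the $i$th coordinate by $e$.
\item $T_m$ is the triangulation of $Q$ cut out by the hyperplanes $x_i\in\frac1m\Z$ and $x_i-x_j\in\frac1m\Z$. It divides each $d$--dimensional face into $m^d$ small cubes, and each of these into $d!$ simplices. Every $N$--simplex of $T_m$ has an edge parallel to each coordinate axis.
\item $\med(a,b,c)$ is the middle one of three real numbers. It is a piecewise linear function of $(a,b,c)$.
\end{itemize}

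Manifolds are piecewise linear (PL), the symbol $\cong$ means PL homeomorphism, and \cite{RS} is our reference for the basic theory.

\begin{definition}
A \emph{triangulation} of a compact $d$--manifold $M$ is a finite simplicial complex $K$ with $|K|\cong M$. Its \emph{valence} is the largest number of $d$--simplices that contain a common point. We write $v(M)$ for the least valence of a triangulation of $M$.
\end{definition}

A bound on the valence in a fixed dimension is the same thing as a finite list of possible vertex links. A $d$--simplex has $d$ facets through a given vertex, so
\begin{equation}\label{E:boundary}
v(\partial M)\le d\,v(M).
\end{equation}

\begin{definition}\label{D:cubical}
Let $K$ be a simplicial complex with vertices $1,\dots,N$. Its \emph{cubical model} is the set of $x\in Q$ such that $\max_i x_i=1$ and $\{i\mid x_i\neq0\}$ is a simplex of $K$.
\end{definition}

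The cubical model is a union of faces of $Q$. It is PL homeomorphic to $|K|$, by the map that sends the barycenter of each simplex to the indicator vector of that simplex and is linear on the barycentric subdivision. If $K$ triangulates a $d$--manifold, the $d$--dimensional faces in the model correspond to pairs consisting of a $d$--simplex and one of its vertices. So if $K$ has valence $L$, each point of the model lies in at most $(d+1)L$ of these faces.

Every PL manifold is built from cones on triangulated spheres, and there are infinitely many such cones in each dimension greater than one. We prove that finitely many are enough.

\begin{theorem}\label{T:main}
For each $n$ there is a number $L(n)$ such that $v(M)\le L(n)$ for every compact PL $n$--manifold $M$. In particular, there is a finite set of triangulated $(n-1)$--spheres such that every closed PL $n$--manifold has a triangulation with all of its vertex links in this set.
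\end{theorem}

Cooper and Thurston \cite{CT} showed that five links suffice for closed orientable $3$--manifolds. For smooth manifolds of any dimension, a bound comes from triangulating at a small scale with uniformly fat simplices, as in Whitney \cite{Whitney} or Cheeger, M\"uller and Schrader \cite{CMS}. This settles the closed case of Theorem~\ref{T:main} for $n\le7$, where every PL manifold can be smoothed \cite{HM}. It stops working in dimension $8$, where non-smoothable manifolds appear \cite{EK}, and we know of no earlier bound for any $n\ge8$. Subdivision alone does not help, because a bad vertex looks the same at every scale.

The closest work that we know in the PL category is that of Manin and Weinberger \cite{MW}. They fill a null-cobordant triangulated manifold of bounded valence by a manifold of bounded valence and nearly linear size. There the bound on the given manifold is a hypothesis, and the filling is not prescribed. Here the PL type is prescribed and nothing is assumed about it. The use of finite complexes to classify local structures goes back to Levitt and Rourke \cite{LR}. The idea of viewing a PL manifold as a union of smooth strata with conical singularities is due to Levitt \cite{Levitt} and to Akbulut and Taylor \cite{AT}.

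Theorem~\ref{T:main} lets us describe all PL $n$--manifolds inside a single group. Let
\[
G_{n,m}=\langle s_0,\dots,s_n\mid s_i^2,\ (s_is_j)^m\ \ (i\ne j)\rangle .
\]
Its Coxeter complex $\Sigma_{n,m}$ is obtained from $G_{n,m}\times\Delta^n$ by identifying $(g,x)$ with $(gs_i,x)$ whenever $x$ lies in the facet opposite the $i$th vertex.

\begin{corollary}
For each $n\ge2$ there is an $m$ such that every closed connected PL $n$--manifold is PL homeomorphic to $\Gamma\backslash\Sigma_{n,m}$ for some finite index subgroup $\Gamma$ of $G_{n,m}$.
\end{corollary}

\begin{proof}
Put $L=\max(3,L(n))$ and $m=L!$. Take a triangulation of valence at most $L$, and let $K'$ be its barycentric subdivision, with each vertex colored by the dimension of the simplex it comes from. Let $s_i$ send an $n$--simplex of $K'$ to its neighbor across the facet opposite the vertex of color $i$. At most $2L$ of the $n$--simplices surround any $(n-2)$--simplex of $K'$, so the cycles of $s_is_j$ have length at most $L$. Thus $G_{n,m}$ acts on the right on the set of $n$--simplices, and it acts transitively. If $\Gamma$ is a stabilizer, then $\Gamma\backslash\Sigma_{n,m}$ consists of the $n$--simplices of $K'$ glued along their facets. In a manifold, any two $n$--simplices containing a given face are joined by a chain of facet crossings that all contain that face. So the result of the gluing is $K'$.
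\end{proof}

Our $L(n)$ is not explicit. It depends on a finite skeleton of the classifying space $BPL$, whose finiteness rests on the finiteness of the groups of exotic spheres. We also do not know whether every triangulation of $\partial M$ of bounded valence extends to one of $M$ of bounded valence. The explicit part of the argument is the following statement, in which a \emph{domain} is a compact PL submanifold of codimension zero.

\begin{proposition}\label{P:domain}
If $X$ is a domain in a closed $d$--manifold $W$, then
\[
v(X)\le c_d\,v(W),\qquad\text{where } c_d=2^d\,(d+1)!\,(d+2)!\,.
\]
\end{proposition}

The constant does not depend on how $X$ sits in $W$. To prove this we describe $X$ by a function on the cube, make the function smooth, and then make it linear on the simplices of $T_m$ for some large $m$. Three lemmas show that these changes preserve the PL type of $X$.

\begin{definition}
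Let $0<\epsilon<1/2$. A function $q\colon Q\to\R$ is \emph{$\epsilon$--flat} if $q(\pi_{i,e}x)=q(x)$ whenever $|x_i-e|\le\epsilon$. A map $h$ from a subset of $Q$ to $Q$ is \emph{$\epsilon$--flat} if
\[
h(x)_i=x_i\quad\text{and}\quad h(\pi_{i,e}x)=\pi_{i,e}h(x)\qquad\text{whenever } |x_i-e|\le\epsilon .
\]
Let $q$ be an $\epsilon$--flat PL function and put $Y=q^{-1}(0)$. An \emph{$\epsilon$--flat bicollar} for $q$ is a PL homeomorphism $\Phi\colon Y\times J\to q^{-1}(J)$, where $J$ is an open interval containing $0$, such that $q\Phi(z,u)=u$ and each map $\Phi(\cdot,u)$ is $\epsilon$--flat and keeps every point in its open face.
\end{definition}

We use two elementary facts about a compact polyhedron $P$.
\begin{itemize}
\item[(A)] Suppose that $f\colon P\to\R$ is linear on the simplices of a triangulation and does not take the value $b$ at a vertex. Then, over a small interval about $b$, the map $f$ is a PL product, with a trivialization that respects every subcomplex.
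\item[(B)] Suppose that $f,f'\colon P\to[0,\infty)$ are PL and have the same zero set. Then $f^{-1}(a)\cong f'^{-1}(a')$ for all small $a,a'>0$. Indeed, both are frontiers of regular neighborhoods of the zero set.
\end{itemize}
Recall also that if $Y\times J$ is a PL manifold, then so is $Y$.

\begin{lemma}\label{L:flat}
Let $W\subset Q$ be a union of faces that is a closed $d$--manifold, and let $X\subset W$ be a domain. For some $\epsilon$ there is an $\epsilon$--flat PL function $q$, with an $\epsilon$--flat bicollar, such that $W\cap\{q\le0\}\cong X$.
\end{lemma}

\begin{proof}
Choose a bicollar $\partial X\times[-1,1]$ in $W$. Let $f$ be the second coordinate there, $-1$ on the rest of $X$, and $1$ on the rest of $W$. Extend $f$ to a PL function on $Q$. Then $W\cap\{f\le b\}\cong X$ whenever $|b|<1$.

For $0\le s\le 1/4$ define $\rho_s\colon[0,1]\to[0,1]$ by
\[
\rho_s(t)=\med\bigl(0,\ t+\med(-s,\,t-\tfrac12,\,s),\ 1\bigr).
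\]
This is PL in $(t,s)$, and $\rho_0$ is the identity. The map $\rho_s$ sends $[0,s]$ to $0$, sends $[1-s,1]$ to $1$, and sends $[s,1-s]$ homeomorphically onto $[0,1]$. Let $R_s\colon Q\to Q$ apply $\rho_s$ to every coordinate.

Triangulate $Q\times[0,1/4]$ so that $(x,s)\mapsto f(R_sx)$ is linear on simplices, and choose $b\in(-1,1)$ that is not its value at a vertex. By (A),
\[
Z=\{(x,s)\in W\times[0,1/4]\mid f(R_sx)\le b\}
\]
is a compact $(d+1)$--manifold. Write $Z_s$ for its slice at height $s$. The slice $Z_0\cong X$ is a domain in $\partial Z$.

We apply (B) to two functions on $Z$ with zero set $Z_0$. The first is $s$. The second is the maximum of the coordinate of a collar of $\partial Z$ in $Z$ and the coordinate of an outer collar of $Z_0$ in $\partial Z$, extended to be positive elsewhere. A small level set of the second function is $Z_0$ with a collar attached. Hence $Z_\epsilon\cong X$ for small $\epsilon>0$. Fix such an $\epsilon$ and put $q=fR_\epsilon-b$. This function is $\epsilon$--flat, and $W\cap\{q\le0\}\cong Z_\epsilon$.

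It remains to find the bicollar. Let $Q'=[\epsilon,1-\epsilon]^N$, and let $c\colon Q\to Q'$ be the nearest point retraction, so that $q=qc$. By (A), the function $f$ is a product near the level $b$, compatibly with the faces of $Q$. The map $R_\epsilon$ restricts to a PL homeomorphism $Q'\to Q$ taking faces to faces. So there is a PL homeomorphism
\[
\Phi'\colon (Y\cap Q')\times J\to q^{-1}(J)\cap Q',\qquad Y=q^{-1}(0),
\]
with $q\Phi'(z,u)=u$, that keeps each point in its open face of $Q'$. Set
\[
\Phi(z,u)=\Phi'(cz,u)+(z-cz).
\]
If $|z_i-e|\le\epsilon$, then $\Phi'(cz,u)_i=(cz)_i$, and so $\Phi(z,u)_i=z_i$. All other coordinates of $\Phi(z,u)$ lie in $(\epsilon,1-\epsilon)$. Thus $c\Phi(z,u)=\Phi'(cz,u)$, and the offset $z-cz$ is unchanged by $\Phi$. It follows that $\Phi$ is a PL homeomorphism onto $q^{-1}(J)$ and is an $\epsilon$--flat bicollar.
\end{proof}

A homeomorphism from a polyhedron into a smooth manifold is \emph{piecewise differentiable} (PD) if it is a smooth embedding on each closed simplex of some triangulation. A \emph{smoothing} of a PL manifold is a smooth structure for which the identity is PD. A \emph{PD isotopy} is a level-preserving PD homeomorphism of products with $[0,1]$. A smoothing of $Y\times J$ is a \emph{product} if it is the product of a smoothing of $Y$ with the usual structure on $J$. We need the product theorem of Cairns and Hirsch \cite{Cairns,Hirsch} in its local relative form; see \cite[Part I]{HM}. It has no restriction on the dimension.
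\begin{itemize}
\item[(CH)] Let $Y$ be a PL manifold without boundary, $J$ an open interval containing $0$, and $\alpha$ a smoothing of $Y\times J$. Suppose that $\alpha$ is a product on $U\times J$, where $U\subset Y$ is open and has compact complement. Then there is a PD isotopy $g_s\colon Y\times J\to(Y\times J)_\alpha$, starting at the identity and equal to the identity outside a compact set, such that $g_1^*\alpha$ is a product on $Y\times J'$ for some smaller open interval $J'$ containing $0$.
\end{itemize}

\begin{definition}
A continuous function $p\colon Q\to\R$ is \emph{regular} if, for some $\delta>0$, it is smooth on $O=\{|p|<\delta\}$ and its restriction to $O\cap F^\circ$ has nowhere vanishing differential for every face $F$.
\end{definition}

\begin{lemma}\label{L:smooth}
Let $q$ be an $\epsilon$--flat PL function with an $\epsilon$--flat bicollar $\Phi$. There is a face-preserving PD homeomorphism $h$ of $Q$, which is $\eta$--flat for some $\eta>0$, such that $qh^{-1}$ is regular.
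\end{lemma}

\begin{proof}
Put $Y=q^{-1}(0)$ and $Y_F=Y\cap F^\circ$. The map $\Phi$ identifies $Y_F\times J$ with an open subset of $F^\circ$. So $Y_F$ is a PL manifold without boundary, and it is empty if $F$ is a vertex. Given a face-preserving PD homeomorphism $h$, call $F$ \emph{good} if the smoothing of $Y_F\times J$ pulled back from $F^\circ$ by $h\Phi$ is a product.

We make the faces good one at a time, in order of increasing dimension, shrinking $J$ as we go. At each stage $h$ will be $\eta$--flat for some $\eta\le\epsilon$. We begin with the identity, for which the vertices are good.

Let $F$ be the next face, and let $\alpha$ be the pulled back smoothing of $Y_F\times J$. For a free coordinate $i$ of $F$ and $e\in\{0,1\}$, put
\[
G=F\cap\{x_i=e\},\qquad U_{i,e}=\{z\in Y_F\mid |z_i-e|<\eta\}.
\]
Since $q$ is flat, $z\mapsto(\pi_{i,e}z,z_i)$ identifies $U_{i,e}$ with the product of $Y_G$ and an open interval. Since $\Phi$ and $h$ are flat, in these coordinates we have
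\[
h\Phi(z,u)=\bigl(h\Phi(\pi_{i,e}z,u),\,z_i\bigr).
\]
The face $G$ is already good, so $\alpha$ is a product on $U_{i,e}\times J$. These products agree on overlaps, as they are all restrictions of $\alpha$. The union $U$ of the sets $U_{i,e}$ has compact complement in $Y_F$. So (CH) applies and gives an isotopy $g_s$.

Define $k_s\colon F\to F$ to be $h\Phi g_s\Phi^{-1}$ on $\Phi(Y_F\times J)$ and $h$ elsewhere. This is a PD isotopy. It starts at $h|_F$, and it agrees with $h$ outside a compact set $A\subset F^\circ$.

We now extend $k_1$ over $Q$. Write a point of $Q$ as $(x,t)$, where $x\in F$ records the free coordinates and $t$ records the distances of the other coordinates from their values on $F$. Let $|t|$ be the largest entry of $t$, or $0$ if $F=Q$. By flatness, $h(x,t)=(h(x),t)$ for $|t|\le\eta$. Choose a PL function $\lambda\colon[0,1]\to[0,1]$ equal to $1$ on $[0,\eta/3]$ and to $0$ on $[2\eta/3,1]$, and put
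\[
\hat h(x,t)=
\begin{cases}
\bigl(k_{\lambda(|t|)}(x),\,t\bigr)&\text{if }|t|\le\eta,\\
h(x,t)&\text{otherwise.}
\end{cases}
\]
This is a face-preserving homeomorphism. It is PD because $t\mapsto\lambda(|t|)$ is PL and its differential is block triangular with invertible diagonal blocks. It agrees with $h$ on every face that does not contain $F$, so the earlier faces stay good. On $F$ we have $\hat h\Phi=h\Phi g_1$, so $F$ is good once $J$ is replaced by $J'$.

Finally, $\hat h$ is $\hat\eta$--flat whenever $\hat\eta\le\eta/3$ and $\hat\eta$ is less than the distance from $A$ to $\partial F$. There are three cases. If a free coordinate is within $\hat\eta$ of $0$ or $1$, then $\hat h=h$ at the point and at its projection. The same holds if an entry of $t$ is within $\hat\eta$ of $1$. If an entry of $t$ is at most $\hat\eta$, then setting it to $0$ changes neither $\lambda(|t|)$ nor the truth of $|t|\le\eta$. This completes the induction.

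When all faces are good, put $p=qh^{-1}$ and choose $(-\delta,\delta)\subset J$. On each open face, $p$ is the projection to $J$ in a smooth product structure, so it is a submersion on $\{|p|<\delta\}$. The inverse of a face-preserving $\eta$--flat homeomorphism is $\eta$--flat, so $p$ is $\eta$--flat. Near a point of $F^\circ$ it therefore depends only on the free coordinates of $F$. Hence $p$ is smooth on all of $\{|p|<\delta\}$.
\end{proof}

\begin{lemma}\label{L:stable}
Let $p$ be regular, with $O$ as in the definition. There are a compact set $C\subset O$ and a number $\kappa>0$ with the following property. Suppose that $f$ and $g$ are PL functions on $Q$ that are within $\kappa$ of $p$ everywhere, and that at each point of $C$ the gradients of all their linear pieces are within $\kappa$ of $\nabla p$. Then a face-preserving PL homeomorphism of $Q$ carries $\{f\le0\}$ onto $\{g\le0\}$.
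\end{lemma}

\begin{proof}
At each point of $p^{-1}(0)$, some partial derivative $\partial_ip$ is nonzero for a coordinate $i$ whose value there lies in $(0,1)$. By compactness there are closed boxes $B_1,\dots,B_r\subset O$, coordinates $i_1,\dots,i_r$ and a number $c>0$ such that:
\begin{itemize}
\item the interiors of the $B_j$, relative to $Q$, cover $p^{-1}(0)$;
\item on $B_j$ we have $0<x_{i_j}<1$ and $|\partial_{i_j}p|\ge3c$.
\end{itemize}
Choose PL functions $\varphi_j\ge0$, supported in these interiors, and $a>0$, such that $\sum\varphi_j\ge1$ on $\{|p|\le a\}$. Let $C=\bigcup B_j$. Choose $\kappa<\min(a,c)$ so small that each of the functions
\[
\psi_j=2\kappa(\varphi_1+\dots+\varphi_j),\qquad 0\le j\le r,
\]
is $c$--Lipschitz.

Given $f$ and $g$, put
\[
f_j=f+\med(-\psi_j,\ g-f,\ \psi_j).
\]
Then $f_0=f$. On $\{|p|\le a\}$ we have $f_r=g$. Elsewhere $f_r$ lies between $f$ and $g$, and both of these have the sign of $p$. So $\{f_r\le0\}=\{g\le0\}$.

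The functions $f_{j-1}$ and $f_j$ agree outside the support of $\varphi_j$. Each of their linear pieces is a piece of $g$, of $f\pm\psi_{j-1}$, or of $f\pm\psi_j$. So on $B_j$ their derivatives in the direction $i_j$ have the sign of $\partial_{i_j}p$ and absolute value at least $c$. Thus, on each segment that crosses $B_j$ in this direction, both functions are strictly monotone, and they agree at the two ends.

There is therefore a unique map $\theta_j\colon Q\to Q$ that is the identity outside $B_j$, preserves each of these segments, and satisfies $f_j\theta_j=f_{j-1}$. It is a PL homeomorphism. Indeed, replacing the coordinate $x_{i_j}$ by $f_{j-1}(x)$ or by $f_j(x)$ defines two PL embeddings of $B_j$ with the same image, and $\theta_j$ is the first followed by the inverse of the second. It is face-preserving because it changes only the coordinate $x_{i_j}$, within $(0,1)$. The composition $\theta_r\cdots\theta_1$ is the required homeomorphism.
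\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:domain}]
Take a triangulation of $W$ of valence $L=v(W)$, and identify $W$ with its cubical model in $Q$. Take $q$ from Lemma~\ref{L:flat} and $h$ from Lemma~\ref{L:smooth}, and put $p=qh^{-1}$. We construct two PL functions to which Lemma~\ref{L:stable} applies.

For the first, choose a triangulation of $Q$ on whose simplices $q$ is linear and $h$ is a smooth embedding. Being flat, $h$ extends to a PD homeomorphism of $\R^N$, so Whitehead's approximation theorems apply \cite[\S\S8--9]{Munkres}. They give subdivisions for which the map $h'$ that agrees with $h$ at vertices and is linear on simplices is an embedding, and is as close as we like to $h$ in the $C^1$ sense on each simplex. Faces are convex, so $h'$ maps each face into itself. By induction on dimension it maps $\partial F$ homeomorphically onto $\partial F$, and hence $F$ onto $F$. So $h'$ is a face-preserving PL homeomorphism.

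Put $f=qh'^{-1}$. Then $W\cap\{f\le0\}\cong X$, and $f$ is uniformly close to $p$. Let $\tau$ be an $N$--simplex of the subdivision, and let $x\in\tau$ with $h(x)\in O$. Computing all differentials on $\tau$, we have
\[
df_{h'(x)}=dq\circ(dh')^{-1},\qquad dp_{h(x)}=dq\circ(dh_x)^{-1}.
\]
The linear maps $dq$ and $(dh_x)^{-1}$ are bounded independently of the subdivision. So, for $h'$ close enough to $h$, the function $f$ satisfies the hypotheses of Lemma~\ref{L:stable}.

For the second function, let $g$ agree with $p$ at the vertices of $T_m$ and be linear on its simplices. On an $N$--simplex, each partial derivative of $g$ is a difference quotient of $p$ along an edge. So $g$ also satisfies the hypotheses of Lemma~\ref{L:stable} when $m$ is large. We conclude that
\[
X\cong W\cap\{g\le0\}.
\]

The right hand side is a complex of convex cells. Its $d$--cells have the form $\sigma\cap\{g\le0\}$, where $\sigma$ is a $d$--simplex of $T_m$ in $W$. Triangulate it by barycentric subdivision. A point of $W$ lies in at most $(d+1)L$ of the $d$--dimensional faces of $Q$ that make up $W$. Within each of these it lies in at most $2^dd!$ of the simplices $\sigma$. Each $d$--cell has at most $d+2$ facets, and a flag of its faces is determined by a sequence of $d$ distinct facets, so the cell is divided into at most $(d+2)!$ simplices. The valence is therefore at most
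\[
(d+1)L\cdot2^dd!\cdot(d+2)!=c_dL,
\]
whatever the values of $N$ and $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
We may assume that $n\ge1$. We first construct a closed manifold $B$, of dimension $n+k$ and depending only on $n$, such that $M\times D^k$ embeds in $B$ for every closed PL $n$--manifold $M$.

Let $BPL$ be the classifying space for stable PL microbundles. The groups $\pi_i(PL/O)$ are finite \cite{HM,KM,Cerf}, and the groups $\pi_i(BO)$ are finitely generated. So $\pi_1(BPL)=\Z/2$, and every $\pi_i(BPL)$ is finitely generated. Starting from the projective plane and attaching finitely many cells in each dimension, we obtain a finite polyhedron $P$ with an $n$--connected map $P\to BPL$. (At each stage the relative homotopy group to be killed is finitely generated, by Serre's theorem.) Represent this map by a PL microbundle $\xi$ over $P$.

Embed $P$ in a Euclidean space, and extend $\xi$ over an open regular neighborhood $V$ of $P$. A neighborhood $E$ of the zero section in the total space is a PL manifold. Recall that if a submanifold $S$ of a manifold $S'$ has a normal microbundle $\nu$, then the tangent microbundles satisfy $\tau_{S'}|_S\cong\tau_S\oplus\nu$; see \cite{Milnor} and \cite[Part II]{HM}. Since $\tau_V$ is trivial, $\tau_E|_P$ is stably isomorphic to $\xi$. After multiplying $E$ by a Euclidean space, we may assume that $\dim E=n+k$ with $k\ge n+3$. Let $B_0$ be a domain in $E$ containing $P$ in its interior, and let $B$ be the double of $B_0$.

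Now let $M$ be a closed $n$--manifold. Since $P\to BPL$ is $n$--connected, there is a map $M\to P$ that pulls $\xi$ back to the stable class of $\tau_M$. By general position, this map is homotopic in the interior of $B_0$ to a PL embedding, which is locally flat because $k\ge3$. We use two results of Haefliger and Wall \cite{HW}, both valid when $k\ge n+3$: a locally flat $n$--manifold of codimension $k$ has a normal PL microbundle, and a stably trivial PL microbundle of rank $k$ over an $n$--dimensional polyhedron is trivial. Let $\nu$ be a normal microbundle of $M$ in $B$. Then $\tau_M\oplus\nu\cong\tau_B|_M$ is stably isomorphic to $\tau_M$. So $\nu$ is stably trivial, and hence trivial. Thus $M\times D^k$ is a domain in $B$.

By Proposition~\ref{P:domain} and \eqref{E:boundary},
\[
v(M\times S^{k-1})\le(n+k)\,c_{n+k}\,v(B).
\]
For $1\le j\le k-1$, the manifold $M\times D^j$ is a domain in the closed manifold $M\times S^j$, so in the same way
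\[
v(M\times S^{j-1})\le(n+j)\,c_{n+j}\,v(M\times S^j).
\]
Since $M\times S^0$ is two copies of $M$, we obtain
\[
v(M)\le v(B)\prod_{d=n+1}^{n+k}d\,c_d ,
\]
and the right hand side depends only on $n$. Finally, a compact $n$--manifold with boundary is a domain in its double, so one more application of Proposition~\ref{P:domain} bounds its valence by $c_n$ times this number.
\end{proof}

\end{document}
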